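\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bC{\mathbb{C}}\def\bP{\mathbb{P}}\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}\def\bZ{\mathbb{Z}}
\def\cI{\mathcal{I}}\def\cJ{\mathcal{J}}\def\cK{\mathcal{K}}\def\cQ{\mathcal{Q}}
\def\an{\mathrm{an}}\def\ess{\mathrm{ess}}\def\triv{\mathrm{triv}}
\def\diff{\mathrm{d}}
\def\hdeg{\widehat{\deg}}\def\hmu{\widehat{\mu}}
\def\ov{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rk}{rk}
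\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\mean}{mean}

\begin{document}

\title[The Subspace Theorem over adelic curves]{The Subspace Theorem over adelic curves\\ and the inverse problem of Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we prove the parametric Subspace Theorem, with moving targets, over every proper (topological) adelic curve of characteristic zero. No equicontinuity, Northcott or Siegel property is assumed. Schmidt's theorem and, for entire curves of finite positive lower order, Cartan's defect relation are special cases. We then attach to a sequence of algebraic points of large height a family of probability measures on a trivially valued Berkovich space, called its profile. The Subspace Theorem bounds from below the height needed to produce a given profile. Over number fields, we prove that this bound is attained for every profile on every smooth projective variety. Thus the Faltings-W\"ustholz inequalities are the only constraints on approximation by generic algebraic points of unrestricted degree.
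\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Motivations and background}

\subsubsection*{Diophantine approximation over adelic curves}
A proper adelic curve \cite{CM} is a field with a measured family of absolute values satisfying the product formula. S\'edillot's topological adelic curves \cite{Sed} and the closely related globally valued fields \cite{GVF} also cover fields of meromorphic functions. One of their purposes is to turn the analogy between Diophantine approximation and Nevanlinna theory into a common theory. This has been achieved for heights, that is, for the first main theorem. The first question left open in \cite{Sed} concerns the approximation theorems themselves, which correspond to the second main theorem.

Over number fields, the central result is Schmidt's Subspace Theorem \cite{Sch}. Faltings and W\"ustholz \cite{FW} related it to Harder-Narasimhan filtrations. Parametric versions over $\ov{\bQ}$ are due to Evertse-Schlickewei \cite{ES} and Evertse-Ferretti \cite{EF13}, and moving targets were treated by Ru-Vojta \cite{RV}. Over general adelic curves, the approximation theorems of this type that we know of are one-dimensional. Roth's theorem was proved by Corvaja \cite{Cor} for fields with a discrete product formula and by Vojta \cite{Voj} for arithmetic function fields. Dolce and Zucconi \cite{DZ} proved it for adelic curves satisfying equicontinuity and integrability conditions (see \cite{LZ} for quantitative statements). Some hypothesis is unavoidable in these results, since Roth's inequality is false over $\ov{\bQ}$.

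\subsubsection*{The inverse problem}
In Nevanlinna theory, Drasin \cite{Dra} showed that the two main theorems are the only constraints on the defects of a meromorphic function. The arithmetic counterpart asks which local behaviours can be prescribed for algebraic points of a given height. For points of bounded height, the answer is governed by the product formula alone: see the work of Smith \cite{Smi}, Szachniewicz \cite{Sza} and Burgos Gil-Menares-Qu-Sombra \cite{BMQS}. When the height tends to infinity, Roth's theorem shows that further constraints appear in the limit. Wirsing \cite{Wir} found constraints of this kind for points of bounded degree.

\subsection*{Goal}
We look for the form of the Subspace Theorem that holds over \emph{all} proper adelic curves of characteristic zero. We want it to apply on both sides of the analogy, and we want to know whether it gives all the constraints on algebraic points.

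\subsection*{Content of the article}

\subsubsection*{First part}
Let $S=(K,\Omega,\nu)$ be a proper adelic curve of characteristic zero. Fix integers $N,q\geq1$, a measurable map $b:\Omega\to\{1,\dots,q\}$ and an integrable map $c=(c_1,\dots,c_N):\Omega\to\bR^N$. For $A=(A_1,\dots,A_q)\in\GL_N(K)^q$ and $t\geq0$, let $\ov V(A,t)$ be the space $V=K^N$ with the norms
\[
\|v\|_{\omega}=\max_{a}\ e^{-tc_a(\omega)}\,|(A_{b(\omega)}v)_a|_\omega ,
\]
the maximum being replaced by the $\ell^2$-norm at Archimedean places. We write $\hdeg_{A,t}(W)$ for the Arakelov degree of a subspace $W\subset V$. Replacing every absolute value by the trivial one and taking $t=1$, we get the \emph{Faltings-W\"ustholz degree}
\[
\deg_A(W)=\int_\Omega\min\{c_I(\omega):p_{b(\omega),I}\neq0\}\,\nu(\diff\omega).
\]
Here $(p_{j,I})_I$ are the Pl\"ucker coordinates of $A_jW$ and $c_I=\sum_{a\in I}c_a$. Let $P_A$ be the least concave function on $[0,N]$ such that $\deg_A(W)\leq P_A(\dim W)$ for all $W$.

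\begin{theo}\label{thA}
For any $\epsilon>0$, there exists $C=C(S,b,c,\epsilon)$ such that, for all $A\in\GL_N(K)^q$, all $t\geq0$ and all subspaces $W\subset K^N$,
\[
\hdeg_{A,t}(W)\leq t\,P_A(\dim W)+\epsilon t+C(1+h(A)).
\]
For fixed $A$, the Harder-Narasimhan polygon of $\ov V(A,t)$, divided by $t$, converges to $P_A$ as $t\to+\infty$.
\end{theo}

The proof follows Schmidt's plan, and we use the tensor product inequality of Chen-Moriwaki. Schmidt's geometry of numbers is not available, since an adelic vector bundle need not contain small vectors. We replace Davenport's lemma by adjoining a trivial absolute value to $S$. We construct the auxiliary polynomial over $\bZ$ for generic targets and then specialise it.

The usual form of the Subspace Theorem follows under a compactness assumption on the points. Let $s_1,\dots,s_q$ be non-zero linear forms on $K^{n+1}$ with coefficients in a subfield $k$, and set $\lambda_{j,\omega}(x)=\log(\max_a|x_a|_\omega/|s_j(x)|_\omega)$.

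\begin{coro}\label{corB}
Let $\Omega_0\subset\Omega$ be measurable. Let $(x_i)$ be a sequence in $\bP^n(K)$ with $h(x_i)\to+\infty$ and $s_j(x_i)\ne0$, having finitely many terms in each hyperplane defined over $k$. Assume that the functions $\omega\mapsto\lambda_{j,\omega}(x_i)/h(x_i)$ form a relatively compact subset of $L^1(\Omega_0,\nu)$. Then
\[
\limsup_{i\to\infty}\frac1{h(x_i)}\int_{\Omega_0}\max_J\sum_{j\in J}\lambda_{j,\omega}(x_i)\,\nu(\diff\omega)\leq n+1,
\]
where $J$ runs over the sets such that $(s_j)_{j\in J}$ is linearly independent.
\end{coro}

If $\Omega_0$ is a finite set of atoms, the compactness is automatic, and over number fields we recover the theorem of Schmidt and Schlickewei. For an entire curve $f$ of finite positive lower order, the same corollary applied to the points $f(2^iz)$ gives Cartan's defect relation (Corollary \ref{cor:Cartan}). These two statements are classical. What we add is that they are instances of one theorem.

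\subsubsection*{Second part}
We then remove the compactness assumption. Any sequence of points is defined over a countable field, so we take $K$ countable. Let $X\subset\bP^M_K$ be a geometrically integral projective variety of positive dimension, with homogeneous coordinate ring $\bigoplus_nR_n$. For $s\in R_n$ and a point $z$ of $X$ over a valued extension of $K$, set
\[
\lambda_s(z)=-\log\big(|s(z)|/\max\nolimits_a|z_a|^n\big),\qquad u_{z,t}=(\lambda_s(z)/t)_s .
\]
Thus $u_{z,t}$ belongs to the compact metrisable space $\cQ=\prod_s[-\infty,+\infty]$, where $s$ runs over the non-zero homogeneous elements. The Berkovich space $X^{\an}$ of $X$ for the \emph{trivial} absolute value is a closed subset of $\cQ$. It consists of the non-negative semivaluations $u$ which vanish on $K^\times$ and on at least one coordinate.

For $x\in X(\ov K)$ and $\omega\in\Omega$, let $\pi_{x,t,\omega}$ be the law of $u_{z,t}$, where $z$ is uniformly distributed among the conjugates of $x$ in $X(\ov{K_\omega})$. A \emph{profile} is a measurable family $\pi=(\pi_\omega)_{\omega\in\Omega}$ of probability measures on $X^{\an}$. Given $t_i\to+\infty$, we say that $(x_i)$ \emph{has profile $\pi$ at scale $(t_i)$} if, for any $\varphi\in C^0(\cQ)$, the functions $\omega\mapsto\int\varphi\,\diff\pi_{x_i,t_i,\omega}$ converge weak-$*$ in $L^\infty(\Omega,\nu)$ to $\omega\mapsto\int\varphi\,\diff\pi_\omega$. Every sequence has a subsequence with a profile. The profile records, at each place, which proportion of the conjugates approaches each subvariety, and with which exponent.

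For a subspace $0\neq V\subset R_n$ and a probability measure $\rho$ on $X^{\an}$, let
\[
e_V(\rho)=\sup\int\min_a\big(u(s_a)-c_a\big)\,\rho(\diff u)\in[0,+\infty],
\]
where $(s_a)$ runs over the bases of $V$ and $(c_a)$ over the real vectors with sum zero. Set
\[
\Gamma(\pi)=\sup_{n\geq1}\ \sup_{0\neq V\subset R_n}\ \frac1n\int_\Omega e_V(\pi_\omega)\,\nu(\diff\omega).
\]
A sequence is \emph{generic} if each proper closed subset of $X$ contains finitely many of its terms.

\begin{theo}\label{thC}
Let $\pi$ be a profile and let $t_i\to+\infty$.
\begin{itemize}
\item[(1)] Any generic sequence $(x_i)$ in $X(\ov K)$ with profile $\pi$ at scale $(t_i)$ satisfies
\[
\liminf_{i\to\infty} h(x_i)/t_i\geq\Gamma(\pi).
\]
\item[(2)] Assume that $K$ is a number field with its usual adelic structure and that $X$ is smooth. For any real number $\theta\geq\Gamma(\pi)$, there is a generic sequence $(x_i)$ in $X(\ov K)$ with profile $\pi$ at scale $(t_i)$ such that $h(x_i)/t_i\to\theta$.
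\end{itemize}
In the situation of (2), $\pi$ is therefore the profile of a generic sequence at the scale of its heights iff $\Gamma(\pi)\leq1$.
\end{theo}

The main step for (2) is an exchange of limits between the height of the points and the degree of the auxiliary forms (Theorem \ref{th:ess}). On the projective line, the criterion takes the following explicit form. We write $H=e^h$ and $\nu_v=[K_v:\bQ_v]/[K:\bQ]$.

\begin{coro}\label{corD}
Let $K$ be a number field, $a_1,\dots,a_q\in K$ distinct elements and $\Sigma$ a finite set of places. For $v\in\Sigma$, let $\tau_{v,j}>0$ and $p_{v,j}\geq0$ with $\sum_jp_{v,j}\leq1$. The following are equivalent.
\begin{itemize}
\item[(i)] There is a sequence $(x_i)$ in $\ov K$ with $h(x_i)\to+\infty$ such that, for all $v$ and $j$, a proportion at least $p_{v,j}-o(1)$ of the conjugates $z\in\ov{K_v}$ of $x_i$ over $K$ satisfy $|z-a_j|_v\leq H(x_i)^{-\tau_{v,j}+o(1)}$.
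\item[(ii)] We have $\sum_{v,j}\nu_v\,p_{v,j}^2\,\tau_{v,j}\leq2$, and $\sum_v\nu_v\,p_{v,j}\,\tau_{v,j}\leq1$ for every $j$.
\end{itemize}
\end{coro}

The second condition in (ii) is Liouville's inequality. The first one is Roth's when the $p_{v,j}$ are $0$ or $1$, and it gives Wirsing's exponent when they are $0$ or $1/d$. The choice $K=\bQ$, $\Sigma=\{\infty\}$, $p_{\infty,j}=1/q$, $\tau_{\infty,j}=q\geq3$ shows that the compactness assumption cannot be dropped from Corollary \ref{corB}.

\subsection*{Open questions}
The constant in Theorem \ref{thA} is not effective. We do not control the degrees of the points in Theorem \ref{thC} (2), and we prove this statement only over number fields. Finally, our deduction of Cartan's theorem does not cover curves of lower order zero or infinity.

\section*{Conventions and notation}
\begin{itemize}
\item All fields have characteristic zero. A proper adelic curve $S=(K,\Omega,\nu)$ is understood in the sense of either \cite{CM} or \cite{Sed}. In the second case, the pseudo-absolute values restrict to absolute values on any given countable subfield, outside a null set. This yields an adelic curve in the first sense, with the same heights and degrees (\cite{Sed}, \S2.5.2).
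\item Archimedean absolute values extend the usual one on $\bQ$. The set $\Omega_\infty$ of Archimedean places then has finite measure.
\item For a non-zero vector $x$, we set $h(x)=\int\log\max_a|x_a|_\omega\,\nu(\diff\omega)\geq0$. This applies to the coefficients of a polynomial and to the Pl\"ucker coordinates of a subspace. For $\xi\in K$, we set $h(\xi)=h(1,\xi)$. For a tuple of matrices $A$, $|A|_\omega$ is the largest absolute value of an entry and $h(A)=\int\log^+|A|_\omega\,\nu(\diff\omega)$.
\item Adelic vector bundles are Hermitian at Archimedean places and ultrametric elsewhere. Tensor products carry the Hermitian norm at the former and the $\epsilon$-tensor norm at the latter. The degree of a non-zero vector is that of the line it spans.
\end{itemize}

\part{The Subspace Theorem over proper adelic curves}

\section{Twisted adelic vector bundles}\label{sec:slopes}

In this section and the next one, $K$ is countable.

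\subsection{Slopes and symmetric powers}
We use the slope theory of (\cite{CM}, \S4.3). Let $\hmu_1\geq\dots\geq\hmu_N$ be the slopes of an adelic vector bundle $\ov E$, counted with multiplicity, and let $(E^{\geq\mu})_\mu$ be its Harder-Narasimhan filtration. Any subspace $W$ of dimension $k$ satisfies $\hdeg(W)\leq\hmu_1+\dots+\hmu_k$, and $W\subset E^{\geq\mu}$ if $\hmu_{\min}(W)\geq\mu$. By (\cite{CM}, Theorem 5.6.1 and Corollary 5.6.2), there is an absolute multiple $\kappa$ of $\nu(\Omega_\infty)$ such that
\begin{equation}\label{eq:tensor}
\hmu_{\min}(\ov E_1\otimes\dots\otimes\ov E_s)\geq\sum_{j=1}^s\big(\hmu_{\min}(\ov E_j)-\kappa\log\rk E_j\big).
\end{equation}
By duality, the maximal slope of this product is at most $\sum_j(\hmu_{\max}(\ov E_j)+\kappa\log\rk E_j)$. Chen and Yuan \cite{CY} recently showed that one can take $\kappa=0$, but we will not need this.

Let $\ov E_1,\dots,\ov E_m$ have rank at most $N$ and admit orthogonal bases at every place. Let $r_j\geq0$ be integers and $r=\sum r_j$. We equip $\bigotimes_j\Sym^{r_j}E_j$ with the quotient of the tensor product norms. Expand an element in monomials with respect to orthogonal bases. Its norm is then the maximum, over its terms, of the absolute value of the coefficient times the product of the norms of the factors. This is exact at ultrametric places, and holds up to a factor $e^{O_N(r)}$ at Archimedean ones.

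\begin{lemma}\label{lem:sym}
Any non-zero $Q\in\bigotimes_j\Sym^{r_j}E_j$ satisfies $\hdeg(Q)\leq\sum_jr_j\hmu_{\max}(\ov E_j)+O(r)$, where the constant depends only on $N$ and $\nu(\Omega_\infty)$.
\end{lemma}

\begin{proof}
Let $\widetilde Q\in\bigotimes_jE_j^{\otimes r_j}$ be the symmetric lift of $Q$. In any basis, symmetrisation only introduces denominators which are products of multinomial coefficients. These divide $D=\prod_j\mathrm{lcm}(1,\dots,r_j)^N=e^{O(r)}$. Hence $\|D\widetilde Q\|_\omega\leq\|Q\|_\omega$ at ultrametric places, while $\|D\widetilde Q\|_\omega=D\|Q\|_\omega$ at Archimedean ones. We conclude by the dual form of \eqref{eq:tensor}.
\end{proof}

\subsection{Liouville's inequality and exterior powers}

\begin{lemma}\label{lem:Liouville}
We have $\hdeg_{A,t}(V)=t\int\sum_ac_a\,\diff\nu$. Moreover, there is $C_0=C_0(S,b,c)$ such that, for all $A,t,W$,
\[
|\hdeg_{A,t}(W)-t\deg_A(W)|\leq C_0(1+h(A)+h(W)),\qquad \hdeg_{A,t}(W)\leq C_0(1+h(A)+t).
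\]
\end{lemma}

\begin{proof}
The first assertion is the product formula for each of the $\det A_j$ only when $b$ is constant; in general it holds up to the term $-\int\log|\det A_{b(\omega)}|_\omega\,\nu(\diff\omega)$. We remove this term once and for all as follows. Dividing the first row of $A_j$ by $\det A_j$ does not change $\deg_A$. It changes all the degrees $\hdeg_{A,t}(W)$, as well as $h(A)$, by $O(1+h(A))$. Thus \emph{we may and do assume that $\det A_j=1$ for all $j$}, and the first assertion holds under this normalisation.

Let $w$ generate $\Lambda^kW$, where $k=\dim W$, with one coordinate equal to $1$. Let $p_{j,I}$ be the coordinates of $(\Lambda^kA_j)w$. Then
\[
\hdeg_{A,t}(W)=\int_\Omega\min_I\big(tc_I(\omega)-\log|p_{b(\omega),I}|_\omega\big)\nu(\diff\omega)+O(1).
\]
If $p_{j,I}\neq0$, the product formula gives $\int|\log|p_{j,I}||\,\diff\nu=2h(p_{j,I})=O(1+h(A)+h(W))$. This proves the first inequality. For the second one, write the coordinate $1$ of $w$ as a combination of the $p_{j,I}$ whose coefficients are minors of $A_j^{-1}$. We get $-\log\max_I|p_{j,I}|_\omega\leq O(\log^+|A|_\omega+\mathbf 1_{\Omega_\infty}(\omega))$, and we integrate.
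\end{proof}

The bundle $\Lambda^k\ov V(A,t)$ is again of the same type, with matrices $\Lambda^kA_j$ and weights $c_I$.

\begin{lemma}\label{lem:wedge}
Let $\beta_1\geq\beta_2\geq\cdots$ be the sums of $k$ slopes of $\ov V=\ov V(A,t)$ with distinct indices. Then $\hmu_l(\Lambda^k\ov V)=\beta_l+O(1)$, uniformly in $A$ and $t$.
\end{lemma}

\begin{proof}
Consider the sum of the images in $\Lambda^kV$ of the products $V^{\geq y_1}\otimes\dots\otimes V^{\geq y_k}$ with $\sum y_a\geq\beta_l$. It has dimension at least $l$. The wedge map has norm at most $1$ at ultrametric places and at most $\sqrt{k!}$ at the others. By \eqref{eq:tensor}, each of these images thus lies in $(\Lambda^kV)^{\geq\beta_l-O(1)}$. Hence $\hmu_l(\Lambda^k\ov V)\geq\beta_l-O(1)$ for all $l$. Both sequences have sum $\binom{N-1}{k-1}\hdeg(\ov V)$, which gives the reverse inequalities.
\end{proof}

\section{Roth's lemma and the auxiliary polynomial}

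Let $r_1,\dots,r_m\geq1$. We view $\bigotimes_j\Sym^{r_j}K^N$ as a space of multihomogeneous polynomials, in which the vectors of the $j$-th copy of $K^N$ are the linear forms in the $j$-th block of variables.

\subsection{Roth's lemma}
Let $\ell_1,\dots,\ell_m\in K^N$ be non-zero. Complete each $\ell_j$ to a basis and expand a non-zero $P\in\bigotimes_j\Sym^{r_j}K^N$ in these bases. The \emph{index} of $P$ is the least value of $\sum_ja_j/r_j$ over the monomials of $P$, where $a_j$ is the exponent of $\ell_j$. It does not depend on the bases. We check that the classical arguments of Roth and Schmidt (cf.\ \cite{BG}, Chapters 6 and 7) apply over $S$.

\begin{lemma}\label{lem:Roth}
For any $\delta>0$, there is $\eta=\eta(m,N,\delta,\nu(\Omega_\infty))>0$ with the following property. If $r_{j+1}\leq\eta r_j$ for $j<m$ and $h(P)+r_1\leq\eta\,r_jh(\ell_j)$ for all $j$, then $P$ has index at most $\delta$.
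\end{lemma}

\begin{proof}
After permuting the variables and scaling, we have $\ell_j=(1,-\xi_j,\dots)$ with $h(\xi_j)\geq h(\ell_j)/N$. For each variable other than the first two of a block, in turn, divide $P$ by the highest possible power of this variable and set it equal to $0$. Then set the second variable of each block equal to $1$. These operations do not increase the height and do not decrease the index. It is thus enough to treat a polynomial $P\in K[X_1,\dots,X_m]$ of partial degrees at most $r_j$, and its index at $(\xi_1,\dots,\xi_m)$ for the weights $1/r_j$.

If $m=1$ and $(X-\xi_1)^a$ divides $P$, then Gauss's lemma and the multiplicativity of the Mahler measure give $a\,h(\xi_1)\leq h(P)+O(r_1)$, as required.

Let $m\geq2$. Write $P=\sum_{l=1}^sF_l(X_1,\dots,X_{m-1})G_l(X_m)$ with $s\leq r_m+1$ minimal. By the Wronskian criterion, there are divided derivatives $\partial_0,\dots,\partial_{s-1}$ in $X_1,\dots,X_{m-1}$, of order less than $s$, such that
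\[
D=\det\Big(\tfrac1{l!}\,\partial_{l'}\,\partial_{X_m}^{\,l}P\Big)_{0\leq l,l'<s}=D_1(X_1,\dots,X_{m-1})\,D_2(X_m)\neq0 .
\]
Bounding the determinant at each place gives $h(D_1)+h(D_2)=h(D)\leq s(h(P)+O(r_1))$. The partial degrees of $D_1$ and $D_2$ are at most $sr_j$. Given $\delta'>0$ and $\eta$ small enough, induction shows that $D$ has index at most $2s\delta'$ for the weights $1/r_j$.

Let $\iota$ be the minimum of $1$ and the index of $P$. Expanding the determinant, we see that the index of $D$ is at least $\sum_{l<s}(\iota-l/r_m)^+-s\eta$. At least $s\iota/4$ of these terms are at least $\iota/2$. Hence $\iota^2/8\leq2\delta'+\eta$, and the lemma follows.
\end{proof}

\subsection{A generic Siegel lemma}
Let $\cI$ be the set of exponents $\alpha=(\alpha_{j,a})$ of the monomials of $\bigotimes_j\Sym^{r_j}K^N$, and let $r=\sum r_j$.

\begin{lemma}\label{lem:Siegel}
Let $A^{(1)},\dots,A^{(m)}\in\GL_N(K)^q$ and let $\cJ\subset\cI$ with $|\cJ|\leq|\cI|/(4q)$. There is a non-zero $P\in\bigotimes_j\Sym^{r_j}K^N$ such that the polynomials $P_e=(\bigotimes_j\Sym^{r_j}A^{(j)}_e)P$, $1\leq e\leq q$, have no monomial with exponent in $\cJ$, and such that each coefficient $y$ of $P,P_1,\dots,P_q$ satisfies
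\[
\forall\omega\in\Omega,\quad\log|y|_\omega\leq C(m,N,q)\sum_jr_j\big(\mathbf 1_{\Omega_\infty}(\omega)+\log^+|A^{(j)}|_\omega\big).
\]
\end{lemma}

\begin{proof}
Replace the $u=qN^2$ entries of each $A^{(j)}$ by a block $Y^{(j)}$ of indeterminates. The conditions on $P$ become at most $|\cI|/4$ linear equations over $\bZ[Y]$. Their coefficients have degree at most $r_j$ in each variable of $Y^{(j)}$, and have integer coefficients bounded by $N^r$.

Fix an integer $d_0$ with $(1+1/d_0)^{mu}\leq2$. We look for a solution $p\in\bZ[Y]^{\cI}$ of degree less than $d_0r_j$ in each variable of $Y^{(j)}$. There are $|\cI|\prod_j(d_0r_j)^u=e^{O(r)}$ integer unknowns, and at most half as many equations. Siegel's lemma over $\bZ$ gives a solution $p\neq0$ with coefficients bounded by $e^{O(r)}$.

Take a divided derivative of $p$ with respect to $Y$, of least total order among those which do not vanish at $Y=(A^{(j)})_j$. Let $P$ be its value at this point. By Leibniz's rule, $P$ solves the specialised equations. Each $y$ is the value of a polynomial over $\bZ$ of degree $O(r_j)$ in $Y^{(j)}$ and of $\ell^1$-norm $e^{O(r)}$. This gives the bound.
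\end{proof}

\section{Proof of Theorem \ref{thA}}

\subsection{Heights of Harder-Narasimhan subspaces}
Assume that $K$ is countable. Consider a sequence $\ov V_i=\ov V(A^{(i)},t_i)$ with
\begin{equation}\label{eq:seq}
t_i\to+\infty,\qquad h(A^{(i)})=o(t_i).
\end{equation}
By Lemma \ref{lem:Liouville}, its slopes are $O(t_i)$. After extraction, $\hmu_a(\ov V_i)/t_i$ has a limit $\mu_a$ for each $a$.

\begin{proposition}\label{prop:key}
Assume that $\mu_k>\mu_{k+1}$, and let $W_i$ be the member of dimension $k$ of the Harder-Narasimhan flag of $\ov V_i$. Then $h(W_i)=o(t_i)$.
\end{proposition}

\begin{proof}
Suppose, after extraction, that $h(W_i)/t_i$ is bounded below by a positive constant. We apply Lemma \ref{lem:wedge}. The line $\Lambda^kW_i$ has degree $\beta_1$, and $\beta_1-\beta_2=(\mu_k-\mu_{k+1}+o(1))t_i$. For large $i$, this line is therefore the first member of the flag of $\Lambda^k\ov V_i$, with the same limit gap. Hence we may assume that $k=1$. Write $W_i=K\ell_i$ and $g=\mu_1-\mu_2>0$.

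\textbf{Step 1: adjoining a trivial place.} We reduce to the case where
\begin{equation}\label{eq:normal}
\hdeg(\ell_i)=(g+o(1))t_i,\qquad\hmu_{\max}(\ov V_i/K\ell_i)\leq o(t_i),\qquad\int_\Omega\sum_ac_a\,\diff\nu=g .
\end{equation}
Refine the flag of $\ov V_i$ to a complete flag $F_1\subset\dots\subset F_N$. Let $(e_a)$ be the standard basis. By Gaussian elimination, there are a permutation $\sigma$ and vectors
\[
f_a\in F_a\cap\big(e_{\sigma(a)}+\langle e_{\sigma(a+1)},\dots,e_{\sigma(N)}\rangle\big),\qquad 1\leq a\leq N .
\]
After extraction, $\sigma$ does not depend on $i$. Add to $\Omega$ a point $*$ of mass $1$, carrying the trivial absolute value. The adelic curve remains proper and heights are unchanged. At $*$, use the identity matrix and the weights $c_{\sigma(a)}(*)=-\min(\mu_a,\mu_2)$.

The numbers $\min(\mu_a,\mu_2)$ are non-increasing in $a$. Hence $(f_a)$ is an orthogonal basis at $*$, with $\log\|f_a\|_*=t_i\min(\mu_a,\mu_2)$. For large $i$, $\mu_a$ is constant on the indices belonging to one graded piece of the original Harder-Narasimhan flag. The norm induced at $*$ on such a piece is thus constant on non-zero vectors. So the piece remains semistable, and its slope decreases by $t_i\min(\mu_a,\mu_2)$. The new slopes are $(g+o(1))t_i$ for $K\ell_i$ and $o(t_i)$ for all the other pieces. This proves \eqref{eq:normal}.

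\textbf{Step 2: the auxiliary polynomial.} Fix $\epsilon>0$ such that $\epsilon\int\sum_a|c_a|\,\diff\nu\leq g/(2N)$. Then fix $m>4N$ such that $N/(m\epsilon^2)\leq1/(4q)$. Choose $m$ terms of the sequence and relabel them $1,\dots,m$. From now on, $o(\cdot)$ refers to choices for which $t_1$ and all the ratios $t_{j+1}/t_j$ tend to infinity. Set
\[
T=t_m,\qquad r_j=\lceil T/t_j\rceil,\qquad\Theta=\sum_jr_jt_j .
\]
Then $T\leq r_jt_j\leq2T$, $r_{j+1}/r_j=o(1)$ and $\sum_jr_j(1+h(A^{(j)}))=o(T)$.

Let $\cJ$ be the set of $\alpha\in\cI$ such that $|\sum_jt_j\alpha_{j,a}-\Theta/N|>\epsilon\Theta$ for some $a$. For $\alpha$ uniformly distributed in $\cI$ and $a$ fixed, the variables $t_j\alpha_{j,a}$ are independent, lie in $[0,2T]$ and have mean $r_jt_j/N$. Chebyshev's inequality gives $|\cJ|/|\cI|\leq N/(m\epsilon^2)$. Let $P$ be given by Lemma \ref{lem:Siegel}, so that $h(P)=o(T)$.

We view $P$ in $\bigotimes_j\Sym^{r_j}\ov V_j$. Its coefficients in the orthogonal bases defining the norms at $\omega$ are those of $P_{b(\omega)}$. For $\alpha\notin\cJ$, we have
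\[
\sum_{j,a}t_j\alpha_{j,a}c_a(\omega)\geq\Theta\Big(\frac1N\sum_ac_a(\omega)-\epsilon\sum_a|c_a(\omega)|\Big).
\]
Integrating, and using the bound on the coefficients, we obtain
\begin{equation}\label{eq:lower}
\hdeg(P)\geq\frac{g\Theta}{2N}-o(T)\geq\frac{gmT}{2N}-o(T).
\end{equation}

\textbf{Step 3: the leading term.} The ratios $r_jh(\ell_j)/T$ are bounded below, so Lemma \ref{lem:Roth} applies with $\delta=1$. Let $(a_1,\dots,a_m)$ realise the index of $P$, so that $\sum a_j/r_j\leq1$. The coefficient of $\ell_1^{a_1}\cdots\ell_m^{a_m}$ in $P$ defines a non-zero element
\[
Q\in\bigotimes_j\Sym^{r_j-a_j}(V/K\ell_j).
\]
Changing the complements of the lines $K\ell_j$ can only raise the exponents of the $\ell_j$. Since $(a_j)$ is minimal for the product order among the exponents occurring in $P$, the element $Q$ does not depend on these complements.

At each place, $\ell_j$ is part of an orthogonal basis over $K_\omega$. Indeed, in the ultrametric case we exchange it with a basis vector at which its norm is attained. Computing $Q$ in these bases, we get $\|Q\|_\omega\prod_j\|\ell_j\|_\omega^{a_j}\leq\|P\|_\omega$, up to a factor $e^{O(\sum r_j)}$ at Archimedean places. Lemma \ref{lem:sym} and \eqref{eq:normal} now give
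\[
\hdeg(P)\leq\sum_ja_j\hdeg(\ell_j)+\hdeg(Q)+o(T)\leq2gT+o(T).
\]
As $m>4N$, this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{End of the proof}
Suppose that the inequality of Theorem \ref{thA} fails for some $\epsilon$, and let $(A^{(i)},t_i,W'_i)$ be a counterexample with $C=i$. We replace $K$ by a countable field of definition of these data, which can only lower the polygons $P_{A^{(i)}}$. Lemma \ref{lem:Liouville} implies \eqref{eq:seq}. The number $\deg_A(W)$ depends only on which $p_{j,I}$ vanish. So there are finitely many possible polygons, and we may assume that $P_{A^{(i)}}=P$ is constant.

After extraction, the Harder-Narasimhan polygon of $\ov V_i$, divided by $t_i$, converges to a polygon $\widehat P$. It has the same endpoints as $P$. If $k$ is the abscissa of a vertex of $\widehat P$, then Proposition \ref{prop:key} and Lemma \ref{lem:Liouville} give
\[
\widehat P(k)=\lim_i\hdeg_{A^{(i)},t_i}(W_i)/t_i=\lim_i\deg_{A^{(i)}}(W_i)\leq P(k).
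\]
Since $P$ is concave, $\widehat P\leq P$ everywhere. This contradicts the choice of $W'_i$. The last assertion of the theorem follows by applying Lemma \ref{lem:Liouville} to fixed subspaces realising the vertices of $P_A$.\qed

\section{The theorems of Schmidt and Cartan}

\subsection{Schmidt's inequality}

\begin{corollary}\label{cor:param}
Let $(s_{j,a})_a$, $1\leq j\leq q$, be bases of $V=K^N$ defined over a subfield $k$, and assume that $\int\sum_ac_a\,\diff\nu=0$. There is a non-zero subspace $U\subset V$, defined over $k$, with the following property. For any $\epsilon>0$, there is $C$ such that
\[
\int_\Omega\max_a\big(\log|x(s_{b(\omega),a})|_\omega+tc_a(\omega)\big)\nu(\diff\omega)\geq-\epsilon t-C
\]
for all $t\geq0$ and all linear forms $x:V\to K$ which do not vanish on $U$.
\end{corollary}

\begin{proof}
Let $A_j$ give the coordinates in the $j$-th basis. Let $U$ be the largest subspace of $\ov K^N$ of maximal slope $\mu$ for $\deg_A$. It is unique, hence invariant under $\Aut(\ov K/k)$, hence defined over $k$. We have $\mu\geq0$, and $P_A(l)=l\mu$ for $l\leq\dim U$. Lemma \ref{lem:Liouville} and Theorem \ref{thA} give
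\[
\hdeg_{A,t}(U)-\hdeg_{A,t}(U\cap\ker x)\geq(\mu-\epsilon)t-C .
\]
The left-hand side is the integral of the logarithm of the dual norm of $x|_U$. Up to $O(1)$, it is at most the integral in the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Put $t_i=h(x_i)$. After extraction, $\lambda_{j,\cdot}(x_i)/t_i$ converges in $L^1(\Omega_0,\nu)$ to some $f_j$. For $\omega\in\Omega_0$, choose measurably a set $J$ maximising $\sum_{j\in J}f_j(\omega)$, and denote this maximum by $(n+1)f(\omega)$. Complete $(s_j)_{j\in J}$ to a basis using coordinate forms. Give the weight $f_j-f$ to $s_j$ and the weight $-f$ to these coordinate forms. Outside $\Omega_0$, use the coordinate forms with weight $0$. For $x=x_i$ and $t=t_i$, the integral of Corollary \ref{cor:param} is at most $t_i(1-\int_{\Omega_0}f\,\diff\nu+o(1))$. Since $x_i$ does not vanish on $U$ for large $i$, we get $\int_{\Omega_0}f\,\diff\nu\leq1$.
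\end{proof}

\subsection{Example in Nevanlinna theory}
The use of several rescalings of one entire curve goes back to McQuillan \cite{McQ}, and limits of normalised logarithms are used as in Eremenko-Sodin \cite{ErS}. The adelic curve below is a variant of the one in (\cite{Sed}, \S2.5.4).

\begin{corollary}[Cartan]\label{cor:Cartan}
Let $f=(F_0:\dots:F_n):\bC\to\bP^n(\bC)$ be a linearly non-degenerate entire curve of lower order $0<\varrho<+\infty$, with characteristic function $T$. Let $s_1,\dots,s_q$ be non-zero linear forms over $\bC$. Then $\liminf_{r\to\infty}m(r)/T(r)\leq n+1$, where
\[
m(r)=\int_0^{2\pi}\max_J\sum_{j\in J}\lambda_{s_j}(f(re^{\sqrt{-1}\vartheta}))\frac{\diff\vartheta}{2\pi}.
\]
In particular, the defects of hyperplanes in general position have sum at most $n+1$.
\end{corollary}

\begin{proof}
Choose P\'olya peaks \cite{Edr}, namely $r_l\to\infty$ such that $\limsup_lT(ar_l)/T(r_l)\leq a^\varrho$ for all $a>0$. After extraction, $h_i=\lim_lT(2^ir_l)/T(r_l)$ exists for all $i\in\bZ$. This sequence is convex and $h_{-1}<h_0=1$, so $h_i\to+\infty$. Since $h_i\leq2^{i\varrho}$, the set $I$ of those $i\geq0$ with $h_{i+1}\leq2^{\varrho+1}h_i$ is infinite.

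Let $k$ be the field generated by the coefficients of the $s_j$. Let $K$ be the countable field generated over $k$ by the functions $(F_a/F_0)(2^iz)$, $i\geq0$. Each $g\in K$ satisfies $T(2r_l,g)=O(T(r_l))$.

On the unit circle, the Poisson kernels and the Green functions of the disc of radius $3/2$ form a relatively compact subset of $L^1$. By the Poisson-Jensen formula, there is thus a compact, convex, symmetric set $\cK\subset L^1$ such that
\begin{equation}\label{eq:PJ}
\big(\vartheta\mapsto\log|g(re^{\sqrt{-1}\vartheta})|\big)\in(T(2r,g)+O_g(1))\,\cK
\end{equation}
for all meromorphic $g\neq0$ and $r\geq1$. After a diagonal extraction, the limit
\[
\log|g|_\vartheta:=\lim_l\log|g(r_le^{\sqrt{-1}\vartheta})|/T(r_l)
\]
exists in $L^1$ for all $g\in K^\times$. For almost all $\vartheta$, it defines an ultrametric absolute value on $K$. Let $\Omega_0$ be the circle with these absolute values and its probability measure.

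Put $w_l(z)=\log(r_l/|z|)$ for $z\ne0$, and $w_l(0)=\log r_l$. We may also assume that the limits
\[
h'(g_0,\dots,g_m)=\lim_l\frac1{T(r_l)}\sum_{|z|<r_l}w_l(z)\max_a(-\ord_zg_a)
\]
exist for all non-zero tuples in $K$. They define a (non-global) height in the sense of \cite{GVF}. As $K$ is countable, this height comes from an adelic structure $\Omega'$ on $K$ (\cite{GVF}, \S7). By Jensen's formula, $\Omega_0\sqcup\Omega'$ is a proper adelic structure.

The point $x_i=f(2^iz)\in\bP^n(K)$ has height $h_i$ and lies on no hyperplane defined over $k$. By \eqref{eq:PJ}, the function $\vartheta\mapsto\lambda_{j,\vartheta}(x_i)$ is the maximum of $n+1$ elements of $h_{i+1}\cK$. Hence Corollary \ref{corB} applies to $(x_i)_{i\in I}$. It gives $\lim_lm(2^ir_l)/T(2^ir_l)\leq n+1+o(1)$ as $i\to\infty$ in $I$.
\end{proof}

\part{Profiles of algebraic points and the inverse problem}

\section{Profiles}

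We keep the notation of the introduction, with $K$ countable. Discarding the trivial absolute values, we may assume that $\nu$ is $\sigma$-finite.

\subsection{Definitions and first properties}

\begin{lemma}\label{lem:cluster}
Fix $\omega\in\Omega$. Let $z_i$ be points of $X$ over valued extensions of $K_\omega$, and let $t_i\to+\infty$. Then every cluster point of $(u_{z_i,t_i})$ in $\cQ$ lies in $X^{\an}$.
\end{lemma}

\begin{proof}
We have $\lambda_s\geq-g_s(\omega)$, where $g_s\geq0$ is an integrable function determined by the coefficients of $s$. Moreover $\lambda_{ss'}=\lambda_s+\lambda_{s'}$ and $\lambda_{s+s'}\geq\min(\lambda_s,\lambda_{s'})-\log2$. The function $\lambda_s$ is constant if $s\in K^\times$, and its minimum over the coordinates $s$ is $0$. Divide by $t_i$ and pass to the limit.
\end{proof}

By weak-$*$ compactness, applied to a countable dense subset of $C^0(\cQ)$, every sequence therefore has a subsequence with a profile.

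For $\varphi\in C^0(X^{\an})$ and $0\ne s\in R_n$, set
\[
F_\varphi(s)=\min_{u\in X^{\an}}\big(u(s)+n\varphi(u)\big)\in\bR .
\]
This defines a filtration of $R_n$, and $F_\varphi(ss')\geq F_\varphi(s)+F_\varphi(s')$. For $0\neq V\subset R_n$, let $\mu_\varphi(V)$ be the mean of $F_\varphi$ over a basis of $V$ adapted to the filtration. It is also the largest mean of $F_\varphi$ over a basis of $V$.

\begin{lemma}\label{lem:dual}
We have $e_V(\rho)=\sup_\varphi\big(\mu_\varphi(V)-n\int\varphi\,\diff\rho\big)$.
\end{lemma}

\begin{proof}
Given $\varphi$, take an adapted basis and $c_a=F_\varphi(s_a)-\mu_\varphi(V)$. Then $u(s_a)-c_a\geq\mu_\varphi(V)-n\varphi(u)$, which gives one inequality. Conversely, given $(s_a)$, $(c_a)$ and $B>0$, define $\varphi$ by $-n\varphi(u)=\min(B,\min_a(u(s_a)-c_a))$. Then $F_\varphi(s_a)\geq c_a$, so $\mu_\varphi(V)\geq0$. Let $B\to+\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thC} (1)}
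Fix $0\neq V\subset R_n$ and a set $\Omega_0$ of finite measure. On $\Omega_0$, choose bases $(s_{\omega,a})$ of $V$ and weights $c(\omega)$ with sum zero, depending measurably on $\omega$ and taking finitely many values. Outside $\Omega_0$, take a fixed basis and $c=0$. We apply Corollary \ref{cor:param} over the proper adelic curve $S\otimes_K\ov K$. As $(x_i)$ is generic, evaluation at $x_i$ does not vanish on $U$ for large $i$. Thus
\[
n\,\frac{h(x_i)}{t_i}\geq\int_\Omega\int\min_a\big(u(s_{\omega,a})-c_a(\omega)\big)\,\pi_{x_i,t_i,\omega}(\diff u)\,\nu(\diff\omega)-o(1).
\]
Since $\lambda_s\geq\lambda_s^+-g_s$ with $g_s$ integrable, we may replace $u(s_{\omega,a})$ by its positive part, and then discard the complement of $\Omega_0$. After truncation at a level $B$, the integrand is continuous on $\cQ$. Letting $i$ and then $B$ tend to infinity, we get
\[
n\liminf_i\frac{h(x_i)}{t_i}\geq\int_{\Omega_0}\int\min_a\big(u(s_{\omega,a})-c_a(\omega)\big)\,\pi_\omega(\diff u)\,\nu(\diff\omega).
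\]
The supremum defining $e_V$ may be taken over a countable set containing a choice with $c=0$. By monotone convergence, the supremum of the right-hand side over all our choices is $\int e_V(\pi_\omega)\,\nu(\diff\omega)$.\qed

\begin{remark}\label{rem:energy}
The limit $\vol(\varphi)=\lim_n\mu_\varphi(R_n)/n$ exists (\cite{BE}, Theorem 9.8). Following Boucksom-Jonsson \cite{BJ}, define the energy of $\rho$ by $E^\vee(\rho)=\sup_\varphi(\vol(\varphi)-\int\varphi\,\diff\rho)$. Take $V=R_n$ and apply Lemma \ref{lem:dual} and Fatou's lemma. We see that the profile of a generic sequence at the scale of its heights satisfies
\[
\int_\Omega E^\vee(\pi_\omega)\,\nu(\diff\omega)\leq1 .
\]
This form of Roth's theorem requires no assumption on the adelic curve or on the degrees of the points.
\end{remark}

\section{The essential minimum along a ray}

From now on, $K$ is a number field, $X$ is smooth of dimension $d$, and $L=\mathcal O_X(1)$ carries the metrics defining $h$.

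\subsection{Statement}
A \emph{test family} is a family $\varphi=(\varphi_v)_v$ of continuous functions on $\cQ$, almost all zero. We set
\begin{gather*}
\langle\varphi,\pi\rangle=\sum_v\nu_v\int\varphi_v\,\diff\pi_v,\qquad\mu_\varphi(V)=\sum_v\nu_v\,\mu_{\varphi_v}(V),\\
\Vol(\varphi)=\sum_v\nu_v\vol(\varphi_v),\qquad\mu^*(\varphi)=\sup_{n\ge1}\ \sup_{0\neq V\subset R_n}\mu_\varphi(V)/n .
\end{gather*}
By Lemma \ref{lem:dual},
\begin{equation}\label{eq:Legendre}
\Gamma(\pi)=\sup_\varphi\big(\mu^*(\varphi)-\langle\varphi,\pi\rangle\big).
\end{equation}
For $t>0$, let $\ov L_{t,\varphi}$ be the adelic line bundle obtained by multiplying the $v$-adic metric of $L$ by the continuous function $z\mapsto\exp(-t\varphi_v(u_{z,t}))$. Its height function is $x\mapsto h(x)+t\langle\varphi,\pi_{x,t}\rangle$. We write $\mu_{\ess}$ for the essential minimum, namely the least limit of heights along a generic sequence.

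\begin{theorem}\label{th:ess}
For any test family $\varphi$, we have $\lim_{t\to+\infty}\mu_{\ess}(\ov L_{t,\varphi})/t=\mu^*(\varphi)$.
\end{theorem}

\subsection{Reminders}
Fix a flag valuation $\ord$ on $X_{\ov K}$ and let $\Delta\subset\bR^d$ be the Okounkov body of $L$. For $W\subset R_n$, the set $\ord(W)$ of its values on $W\otimes\ov K$ consists of $\dim W$ lattice points of $n\Delta$. To a continuous adelic metric on $L$, Boucksom and Chen \cite{BC} attach a bounded concave function $G_{\ov L}:\Delta\to\bR$. We use the following facts, where $\mean$ denotes the average over $\Delta$.
\begin{itemize}
\item[(G1)] Assume that $W\subset R_n$ is spanned by sections of supremum norm at most $1$ at the finite places and at most $e^{-ny}$ at the infinite ones. Then $G_{\ov L}\geq y$ on $\ord(W)/n$. Moreover, $G_{\ov L}$ depends in a concave and Lipschitz way on the logarithm of the metric. These properties follow from the definition; concavity comes from multiplying sections.
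\item[(G2)] If $\ov L$ is semipositive, then $\mean(G_{\ov L})=h_{\ov L}(X)/((d+1)\deg_LX)$. This is \cite{BC} combined with the arithmetic Hilbert-Samuel theorem.
\item[(G3)] We have $\max G_{\ov L}=\mu_{\ess}(\ov L)$. This is due to Balla\"y \cite{Bal} in the semipositive case and to Qu-Yin \cite{QY} in general.
\end{itemize}
A \emph{Fubini-Study function} on $X^{\an}$ is a function $u\mapsto\frac1k\max_a(c_a-u(s_a))$, where the $s_a\in R_k$ have no common zero. We also need the following fact over the trivially valued field $K$.
\begin{itemize}
\item[(V)] Let $\varphi\in C^0(X^{\an})$. Since $X$ is smooth, the psh envelope $\psi\leq\varphi$ of $\varphi$ is a uniform limit of Fubini-Study functions, and $\vol(\psi)=\vol(\varphi)$ (\cite{BJ,BE}, cf.\ \cite{BGM}, \S1). For any $f\in C^0(X^{\an})$, the function $y\mapsto\vol(\psi+yf)$ is differentiable at $0$ (\cite{BGM}, Theorem A).
\end{itemize}

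\subsection{Proof of Theorem \ref{th:ess}}
Let $g_{t,\varphi}=G_{\ov L_{t,\varphi}}/t$. For fixed $\varphi$ and $t\geq1$, these concave functions are uniformly bounded. Fix an ultrafilter on $\bR_{>0}$ converging to $+\infty$, and let $\Phi(\varphi)$ be the limit of $\mean(g_{t,\varphi})$ along it. By (G1) and Lemma \ref{lem:cluster}, $\Phi$ is concave, and Lipschitz for the seminorm $\sum_v\nu_v\sup_{X^{\an}}|\varphi_v|$. In particular, it depends only on the restrictions of the $\varphi_v$ to $X^{\an}$.

\textbf{Step 1: lower bounds.} We show that
\begin{equation}\label{eq:step1}
\liminf_t\max g_{t,\varphi}\geq\mu^*(\varphi),\qquad\liminf_t\mean\big(\min(g_{t,\varphi},\mu^*(\varphi))\big)\geq\Vol(\varphi).
\end{equation}
Fix $n$. At each $v$ with $\varphi_v\neq0$, choose a basis $(s_{v,a})$ of $R_n$ adapted to $F_{\varphi_v}$, with weights $F_{\varphi_v}(s_{v,a})$. At the other places, take a basis of monomials with weights $0$. We get twisted norms $\|\cdot\|_{v,t}$ on $R_n$, for which the Faltings-W\"ustholz slope is $\mu_\varphi$. Let $W_1\subset\dots\subset W_l=R_n$ be the Harder-Narasimhan flag for $\mu_\varphi$, with slopes $\mu_1>\dots>\mu_l$. Apply Lemma \ref{lem:Liouville} to $W_k$ and Theorem \ref{thA} to its subspaces. We obtain
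\[
\hmu_{\min}\big(W_k,(\|\cdot\|_{v,t})_v\big)\geq t\mu_k-o(t).
\]
By Lemma \ref{lem:cluster}, the supremum norm of $s_{v,a}$ for $n\ov L_{t,\varphi}$ is at most $\exp(-tF_{\varphi_v}(s_{v,a})+o(t))$. So the supremum norms are at most $e^{o(t)}\|\cdot\|_{v,t}$ at a fixed finite set of places, and at most $\|\cdot\|_{v,t}$ at the others. The same lower bound for the minimal slope thus holds for the supremum norms. Minkowski's second theorem and (G1) give
\[
g_{t,\varphi}\geq\mu_k/n-o(1)\quad\text{on }\ord(W_k)/n .
\]
Taking $k=1$ and the supremum over $n$ proves the first inequality of \eqref{eq:step1}.

Since $\mu_k/n\leq\mu^*(\varphi)$, the average of $\min(g_{t,\varphi},\mu^*(\varphi))$ over $\ord(R_n)/n$ is at least $\mu_\varphi(R_n)/n-o(1)$. The sets $\ord(R_n)/n$ equidistribute in $\Delta$, and uniformly bounded concave functions are equi-Lipschitz on compact subsets of the interior of $\Delta$. So this average differs from the mean over $\Delta$ by a quantity which tends to $0$ as $n\to\infty$, uniformly in $t$. This proves the second inequality. In particular, $\Phi\geq\Vol$.

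\textbf{Step 2: Fubini-Study families.} We show that $\Phi(\psi)\leq\Vol(\psi)$ if each $\psi_v$ is a Fubini-Study function. By taking powers and adding sections with very negative weights, we can write $\psi_v(u)=\frac1k\max_a(c_{v,a}-u(s_a))$. Here $s_0,\dots,s_N$ span $R_k$ and do not depend on $v$, and $c_v=0$ for almost all $v$. Embed $X$ in $\bP^N$ by the $s_a$ and let $D$ be its degree.

Up to changing heights by $o(t)$, the bundle $k\ov L_{t,\psi}$ is $\mathcal O(1)$ with the semipositive metrics $|s|_v/\max_a(e^{tc_{v,a}}|s_a|_v)$. For these metrics, the height of $X$ is, up to $O(1)$, the height of its Chow form twisted by the same diagonal matrices (\cite{BGS}, \S4.3; \cite{CM21}, \S3.9). It is therefore equal to $t\sum_v\nu_v\,w(c_v)+O(1)$, where $w(c)$ is the largest $c$-weight of a monomial of the Chow form.

Let $w_m(c)$ be the largest mean $c$-weight of a basis of $R_{km}$ made of monomials of degree $m$ in the $s_a$. The comparison between Chow and Hilbert weights (\cite{EF02}, Theorem 4.1) gives $w(c)/((d+1)D)\leq\liminf_mw_m(c)/m$. Since $F_{\psi_v}(s_a)\geq c_{v,a}$, we have $w_m(c_v)\leq\mu_{\psi_v}(R_{km})$. By (G2), we conclude that
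\[
\Phi(\psi)=\sum_v\nu_v\frac{w(c_v)}{k(d+1)D}\leq\Vol(\psi).
\]

\textbf{Step 3: arbitrary families.} Let $\psi_v$ be the envelope of $\varphi_v$ and let $f=\varphi-\psi\geq0$. By Steps 1 and 2 and by continuity, $\Phi(\psi)=\Vol(\psi)=\Vol(\varphi)$. The function $y\mapsto\Vol(\psi+yf)$ is non-decreasing, hence constant on $[0,1]$. By (V), its derivative at $0$ vanishes. For $y>0$, the concavity of $\Phi$ and the inequality $\Phi\geq\Vol$ give
\[
\Phi(\varphi)-\Phi(\psi)\leq\frac{\Phi(\psi)-\Phi(\psi-yf)}y\leq\frac{\Vol(\psi)-\Vol(\psi-yf)}y .
\]
Letting $y\to0$, we get $\Phi(\varphi)=\Vol(\varphi)$. As the ultrafilter is arbitrary, $\mean(g_{t,\varphi})\to\Vol(\varphi)$.

\textbf{Step 4: conclusion.} Step 3 and \eqref{eq:step1} show that $\mean\big((g_{t,\varphi}-\mu^*(\varphi))^+\big)\to0$. Suppose that $g_{t,\varphi}(y)\geq\mu^*(\varphi)+\delta$ for some $y\in\Delta$ and $\delta>0$. By concavity and uniform boundedness, $g_{t,\varphi}\geq\mu^*(\varphi)+\delta/2$ on $y+\epsilon(\Delta-y)$, for some $\epsilon>0$ independent of $t$ and $y$. The above mean is then at least $\epsilon^d\delta/2$, which is impossible for large $t$. Hence $\max g_{t,\varphi}\to\mu^*(\varphi)$, and we conclude by (G3).\qed

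\section{The inverse problem}

\subsection{A convexity property}
Fix test families $\varphi^1,\dots,\varphi^k$. For $t>0$, let $Z_t\subset\bR^{1+k}$ be the set of limits, along generic sequences, of the vectors
\[
\big(h(x)/t,\langle\varphi^1,\pi_{x,t}\rangle,\dots,\langle\varphi^k,\pi_{x,t}\rangle\big).
\]
Its first coordinate is non-negative, and the others are bounded independently of $t$.

We use the existential closedness of $\ov\bQ$, proved by Szachniewicz \cite{Sza}, in the following form. A \emph{tropical polynomial} is a function $T$ built from linear forms by sums, scalar multiples and maxima. On a globally valued field, it defines the integral $R_T(g)=\int T(\log|g_1|,\dots,\log|g_r|)$. Let $F$ be a globally valued extension of $\ov\bQ$ and let $g\in(F^\times)^r$. Then, for finitely many $T$ and any $\epsilon>0$, there is a $\ov\bQ$-algebra morphism $\sigma:\ov\bQ[g_1^{\pm1},\dots,g_r^{\pm1}]\to\ov\bQ$ such that $|R_T(\sigma g)-R_T(g)|<\epsilon$. Real coefficients are allowed in $T$, by rational approximation, since $\sum_a\int|\log|g_a||$ is itself of the form $R_T(g)$.

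\begin{lemma}\label{lem:convex}
The set $Z_t$ is non-empty, closed and convex, and it is stable under increasing the first coordinate.
\end{lemma}

\begin{proof}
It is closed by a diagonal argument. A generic sequence of bounded height defines, through an ultralimit, a globally valued structure on $F=\ov K(X)$ extending that of $\ov K=\ov\bQ$. Such structures form a convex set. In the above theorem, we may include among the $g_a$ affine coordinates on $X$ and any given non-zero rational function. So every such structure is approximated by a generic sequence. For convexity, it remains to express the coordinates of $Z_t$ by integrals $R_T(g(x))$, up to an arbitrarily small uniform error.

This is clear for $h$. By the Stone-Weierstrass theorem, a continuous function on $\cQ$ is a uniform limit of elements $\chi$ of the vector lattice generated by $1$ and the functions $u\mapsto\max(-B,\min(u(s),B))$. Given $v$, choose $\alpha\in K$ such that $|\alpha|_v>1$ and $|\alpha|_{v'}\leq1$ for all $v'\neq v$. Then $\log^+|\alpha|/\log|\alpha|_v$ is the indicator function of the places above $v$. Multiply each of the constants $1$ and $\pm B$ occurring in $\chi$ by this function. This expresses $\nu_v\int\chi\,\diff\pi_{x,t,v}$ in the form $R_T(g(x))$, as required.

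Finally, choose a finite linear projection $X\to\bP^d$. The preimages of the points $(2^l:\zeta_1:\dots:\zeta_d)$, where the $\zeta_a$ are roots of unity, are Zariski dense and have height $l\log2+O(1)$. So $Z_t$ is unbounded in its first coordinate, and only in this one. Being closed and convex, it is stable under increasing this coordinate.
\end{proof}

\subsection{Proof of Theorem \ref{thC} (2)}
Let $p=(\theta,\langle\varphi^1,\pi\rangle,\dots,\langle\varphi^k,\pi\rangle)$. We claim that the distance from $p$ to $Z_t$ tends to $0$ as $t\to+\infty$. Suppose that it is at least $\delta>0$ along an unbounded sequence of values of $t$. By Lemma \ref{lem:convex}, there are unit vectors $\beta(t)$, with non-negative first coordinate, such that $\beta(t)\cdot(z-p)\geq\delta$ for all $z\in Z_t$. After extraction, they converge. Let $\beta=(\beta_0,\dots,\beta_k)$ be their limit, with its first coordinate increased by $\delta/(4+4\theta)$. Then $\beta_0>0$ and, for large $t$ in our sequence,
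\[
\forall z\in Z_t,\quad\beta\cdot(z-p)\geq\delta/2 .
\]
Put $\varphi=\beta_0^{-1}\sum_{l\geq1}\beta_l\varphi^l$. A generic sequence realising the essential minimum of $\ov L_{t,\varphi}$ has bounded height, so it yields a point of $Z_t$. Using \eqref{eq:Legendre} and $\theta\geq\Gamma(\pi)$, we obtain
\[
\mu_{\ess}(\ov L_{t,\varphi})/t\geq\theta+\langle\varphi,\pi\rangle+\frac{\delta}{2\beta_0}\geq\mu^*(\varphi)+\frac{\delta}{2\beta_0}.
\]
This contradicts Theorem \ref{th:ess} and proves the claim.

Now let $(\varphi^l)_{l\geq1}$ enumerate, for all places $v$, a countable dense set of the test families supported at $v$. Let $(Y_l)_{l\geq1}$ enumerate the proper closed subsets of $X$. By the claim, there is an increasing sequence $T_k\to+\infty$ with the following property. For $t\geq T_k$, some algebraic point $x\notin Y_1\cup\dots\cup Y_k$ satisfies
\[
|h(x)/t-\theta|<1/k,\qquad|\langle\varphi^l,\pi_{x,t}\rangle-\langle\varphi^l,\pi\rangle|<1/k\quad(l\leq k).
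\]
When $T_k\leq t_i<T_{k+1}$, we take for $x_i$ such a point with $t=t_i$.\qed

\subsection{The projective line}
We prove Corollary \ref{corD}. Let $X=\bP^1$ and let $s_j\in R_1$ vanish at $a_j$. Put $u_{v,j}=\tau_{v,j}\ord_{a_j}\in X^{\an}$, and let $u_{\triv}$ be the trivial valuation. Define a profile by
\[
\pi_v=\sum_jp_{v,j}\,\delta_{u_{v,j}}+\Big(1-\sum_jp_{v,j}\Big)\delta_{u_{\triv}}
\]
for $v\in\Sigma$, and $\pi_v=\delta_{u_{\triv}}$ otherwise.

A sequence with profile $\pi$ at the scale of its heights satisfies (i). Conversely, let $\pi'$ be the profile of a subsequence of a sequence satisfying (i). The closed sets $\{u\in X^{\an}:u(s_j)\geq\tau_{v,j}\}$ are disjoint and have $\pi'_v$-measure at least $p_{v,j}$. Their points satisfy $u\geq u_{v,j}$, so $\Gamma(\pi')\geq\Gamma(\pi)$. By Theorem \ref{thC}, (i) is thus equivalent to $\Gamma(\pi)\leq1$. It remains to prove the following formula.

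\begin{proposition}
We have $\Gamma(\pi)=\gamma$, where
\[
\gamma=\max\Big(\frac12\sum_{v,j}\nu_vp_{v,j}^2\tau_{v,j},\ \max_j\sum_v\nu_vp_{v,j}\tau_{v,j}\Big).
\]
\end{proposition}

\begin{proof}
We first fix $v\in\Sigma$, omit it from the notation, and show that
\begin{equation}\label{eq:P1}
\frac n2\sum_jp_j^2\tau_j-O(1)\leq e_{R_n}(\pi_v)\leq\frac{n+1}2\sum_jp_j^2\tau_j .
\end{equation}
Let $m_j=\lfloor np_j\rfloor$. For each $j$ and $0\leq l<m_j$, choose a form of degree $n$ vanishing to order exactly $l$ at $a_j$ and to order at least $m_{j'}$ at the other $a_{j'}$. Give it the weight $-\tau_j(m_j-l)$. Complete these forms to a basis by multiples of $\prod_js_j^{m_j}$, with weight $0$. Then $\min_a(u(s_a)-c_a)$ is at least $\tau_jm_j$ at $u_j$, and at least $0$ at $u_{\triv}$. The mean weight is $-\sum_j\tau_jm_j(m_j+1)/(2n+2)$. Subtracting it from all the weights gives the lower bound.

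For the upper bound, take any basis and any weights with sum zero. Let $c^*=\max_ac_a$ and $z_j=c^*+\min_a(u_j(s_a)-c_a)\geq0$. For $y\geq0$, the basis elements with $c^*-c_a\leq y$ vanish to order at least $(z_j-y)^+/\tau_j$ at each $a_j$, and there is at least one of them. So at least $\sum_j(z_j-y)^+/\tau_j$ indices satisfy $c^*-c_a>y$. Integrating over $y$ gives $(n+1)c^*\geq\sum_jz_j^2/(2\tau_j)$. The integral in the definition of $e_{R_n}(\pi_v)$ is therefore
\[
\sum_jp_jz_j-c^*\leq\sum_j\Big(p_jz_j-\frac{z_j^2}{2(n+1)\tau_j}\Big)\leq\frac{n+1}2\sum_jp_j^2\tau_j .
\]

The spaces $V=R_n$ and $V=Ks_j$ now give $\Gamma(\pi)\geq\gamma$. Moreover, for any non-zero form $f$, we have $e_{fR_m}(\pi_v)=\int u(f)\,\pi_v(\diff u)+e_{R_m}(\pi_v)$. Hence \eqref{eq:P1} yields
\begin{equation}\label{eq:complete}
\sum_v\nu_v\,e_{fR_m}(\pi_v)\leq\gamma(\deg f+m+1).
\end{equation}

Let $\varphi$ be a test family and let $V\subset R_n$ maximise $\mu_\varphi$, so that $V$ is semistable. Write $V=fV'$, where $V'\subset R_m$ has no base point. Then $V'$ contains two coprime forms, so $V'R_e=R_{m+e}$ for $e\geq m$. Thus $V_k=f^kR_{(k+1)m}\subset R_{kn+m}$ is the image of $V^{\otimes k}\otimes R_m$. Apply \eqref{eq:tensor} with trivial absolute values and the submultiplicative norms $e^{-F_{\varphi_v}}$. In this case $\kappa=0$, and we get $\mu_\varphi(V_k)\geq k\mu_\varphi(V)-O(1)$. On the other hand, Lemma \ref{lem:dual} and \eqref{eq:complete} give
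\[
\mu_\varphi(V_k)\leq\gamma(kn+m+1)+(kn+m)\langle\varphi,\pi\rangle .
\]
Letting $k\to\infty$, we find $\mu_\varphi(V)/n\leq\gamma+\langle\varphi,\pi\rangle$. By \eqref{eq:Legendre}, $\Gamma(\pi)\leq\gamma$.
\end{proof}

\end{document}
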